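# Distortion and perfectness in diffeomorphism groups without loss of derivatives

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $r\ge2$, a compactly supported $C^r$ diffeomorphism of the line is distorted in class $C^r$ if and only if its asymptotic variation vanishes. This removes both losses of derivatives in a theorem of Eynard-Bontemps and Navas and answers their two questions. We also classify the distorted $C^1$ diffeomorphisms of the line and the circle. The main tool is a quantitative local perfectness theorem, valid in every dimension and every finite regularity. It implies that $\mathrm{Diff}^r_c(M)_0$ is simple in Mather's exceptional case $r=\dim M+1$.

## 1. Introduction

Throughout, $r\ge1$ is an integer. An element $f$ of a group is *distorted* if it lies in a subgroup generated by a finite set $S$ and the word length satisfies $|f^k|_S/k\to0$. A $C^r$ diffeomorphism of $[0,1]$, $\mathbb R$ or $\mathbb S^1$ is *$C^r$-almost reducible* if it has $C^r$ conjugates arbitrarily $C^r$-close to the identity (on the circle, to a rotation). On $\mathbb R$ the conjugators must have a common compact support. For $r\ge2$, the *asymptotic variation* is
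$$V_\infty(f)=\lim_{k\to\infty}\frac1k\int|D\log Df^k| .$$
For a smooth manifold $M$ without boundary, $\mathrm{Diff}^r_c(M)_0$ is the group of $C^r$ diffeomorphisms that are isotopic to the identity through a compactly supported isotopy.

### Previously known results

Eynard-Bontemps and Militon [EM] proved that, in $\mathrm{Diff}^\infty_c(\mathbb R)$, distortion, almost reducibility and $V_\infty=0$ are equivalent. In finite regularity, the best results are Theorems E and F of Eynard-Bontemps and Navas [EN2]:

* If $f\in\mathrm{Diff}^R_+([0,1])$ and $V_\infty(f)=0$, then $f$ is $C^r$-almost reducible for $r<R/2$. One can take $r=R-1$ if $f-\mathrm{id}$ is nowhere $C^R$-flat.
* If $r\ge3$ and $f\in\mathrm{Diff}^r_c(\mathbb R)$ is $C^r$-almost reducible, then $f$ is distorted in $\mathrm{Diff}^{r-2}_c(\mathbb R)$.

They ask whether each of these losses can be avoided.

In class $C^1$, Navas [Na] proved that the absence of hyperbolic periodic points implies almost reducibility, on the interval and on the circle. Whether it implies distortion is recorded as open in [EM] and [EN2].

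The group $\mathrm{Diff}^r_c(M)_0$ is perfect for $r\ne\dim M+1$ by Mather [Ma], and for $r=\infty$ by Thurston [Th]. To my knowledge the case $r=\dim M+1$ has remained open. The paper [EM] lists it as open for $\mathbb R$ and $\mathbb S^1$, together with local perfectness for every finite $r$.

### New results

**Theorem 1.** For $r\ge1$ and $f\in\mathrm{Diff}^r_c(\mathbb R)$, the following are equivalent:

* (a) $f$ is distorted in $\mathrm{Diff}^r_c(\mathbb R)$;
* (b) $f$ is $C^r$-almost reducible;
* (c) $V_\infty(f)=0$ (if $r\ge2$), or $f$ has no hyperbolic fixed point (if $r=1$).

In $\mathrm{Diff}^r_+(\mathbb S^1)$, almost reducibility implies distortion for every $r\ge1$. An element of $\mathrm{Diff}^1_+(\mathbb S^1)$ is distorted if and only if it has no hyperbolic periodic point.

In particular, for $r\geq 2$, an element of $\mathrm{Diff}^r_c(\mathbb R)$ that is $C^2$-distorted is $C^r$-distorted. Theorem 1 follows from the results below.

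**Theorem 2.** If $r\ge2$, $f\in\mathrm{Diff}^r_+([0,1])$ and $V_\infty(f)=0$, then $f$ is $C^r$-almost reducible.

Write $I_a=[-a,a]^n$, $\|v\|_r=\max_{|\alpha|\le r}\sup|D^\alpha v|$ and $d(f)=\|f-\mathrm{id}\|_r$.

**Theorem 3.** For all $n,r\ge1$ there are $N$ and $\varepsilon_0>0$ with the following property. Every $C^r$ diffeomorphism $f$ of $\mathbb R^n$ supported in $I_1$ with $d(f)\le\varepsilon_0$ is a product of $N$ commutators of $C^r$ diffeomorphisms that are supported in $I_2$ and satisfy $d\le N\sqrt{d(f)}$.

**Corollary 4.** For every connected $M$ of positive dimension and every $r\ge1$, including $r=\dim M+1$, the group $\mathrm{Diff}^r_c(M)_0$ is perfect and simple. In particular, $\mathrm{Diff}^2_+(\mathbb S^1)$ is simple.

**Theorem 5.** Let $U\subset M$ be open, connected and relatively compact, and let $f,h_j\in\mathrm{Diff}^r_c(U)_0$. If $h_jf^{q_j}h_j^{-1}\to\mathrm{id}$ in the $C^r$ topology on $M$ for some integers $q_j\ge1$, then $f$ is distorted in $\mathrm{Diff}^r_c(M)_0$.

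We do not address distortion in $\mathrm{Diff}^r_+([0,1])$, or whether $V_\infty=0$ implies almost reducibility on the circle.

To prove Theorem 3, we reduce the $C^r$ norm of $f$ modulo commutators. Averaging over random translations first makes the top derivatives small outside a set of small measure. The part of $f$ carried by that set is then cut into pieces, which are spread out by an expander. The expander comes from [BIS], which extends the work of Bourgain and Yehudayoff [BY].

Unless stated otherwise, $C$ denotes a constant that depends only on $n$ and $r$ and may change from line to line.

## 2. Proof of Theorem 2

Let $r\ge2$ and let $J$ be a compact interval. We use two known facts. If $f\in\mathrm{Diff}^r_+(J)$ and $V_\infty(f)=0$, then $f$ is the time-one map of a $C^1$ vector field $X$ with $DX=0$ at every zero [EN1]. Moreover, $X$ is $C^{r-1}$ away from its zeros [Yo]. In particular, $Df=1$ at every fixed point. The condition $V_\infty=0$ clearly passes to invariant subintervals.

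Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$.

The first lemma says that any small map with the right germs at the endpoints can be turned into a small conjugate of $f$. The idea is to speed the map up until its displacement is as large as its $C^r$ norm. Sergeraert's series [Se] then gives estimates with no loss.

**Lemma 6.** For $0<\sigma\le1$ there are $C_\sigma,\varepsilon_\sigma>0$ with the following property. Let $f\in\mathrm{Diff}^r_+(J)$ have no interior fixed point and satisfy $V_\infty(f)=0$. Let $J'$ be a compact interval with length in $[\sigma,1]$. Let $A_-$ and $A_+$ be increasing affine maps sending the left, respectively right, endpoint of $J$ to that of $J'$. Suppose that $w\in C^r(J')$ has no interior zero, that $\|w\|_r\le\varepsilon\le\varepsilon_\sigma$, and that $\mathrm{id}+w=A_\pm fA_\pm^{-1}$ near the respective endpoints.

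Then there are $k\in\mathbb Z$ and a $C^r$ diffeomorphism $h:J\to J'$, equal to $A_-$ near the left endpoint and to $A_+f^k$ near the right endpoint, with $d(hfh^{-1})\le C_\sigma\varepsilon$.

*Proof.* We may assume that $w>0$ in the interior. The other case follows by reflecting and then precomposing $h$ with a power of $f$. We may also rescale so that $J'=[0,5]$, since this changes norms by factors bounded in terms of $\sigma$ and $r$.

Fix a smooth $\beta:[0,5]\to[0,1]$ that vanishes near the endpoints and equals $1$ on $[1,4]$. Put
$$g=\mathrm{id}+(1-\beta)w+\beta\varepsilon .$$
For small $\varepsilon$ this is a diffeomorphism with $d(g)\le C\varepsilon$. It satisfies $0<g(x)-x\le\varepsilon$ on $(0,5)$ and $g(x)=x+\varepsilon$ on $[1,4]$. The function $G=\log Dg$ satisfies $\|G\|_{r-1}\le C\varepsilon$.

Let $\psi:\mathbb R\to\operatorname{int}J$ be an integral curve of $X$. It is a $C^r$ diffeomorphism with $\psi(t+1)=f(\psi(t))$, and $\psi''/\psi'=DX\circ\psi$ tends to $0$ at $\pm\infty$. The map $A_\pm\psi$, considered near $\pm\infty$, extends uniquely to a $C^r$ diffeomorphism $\psi_\pm:\mathbb R\to(0,5)$ with $\psi_\pm(t+1)=g(\psi_\pm(t))$. We claim that
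$$e^{-1}\le\frac{\psi_\pm'(t)}{\psi_\pm(t+1)-\psi_\pm(t)}\le e,\qquad |\psi_\pm^{(j)}|\le C\varepsilon^j\quad(1\le j\le r).\tag{1}$$

Let $u=\log\psi_-'$. Since $u(t+1)-u(t)=G(\psi_-(t))$ and $u'\to0$ at $-\infty$,
$$u'(t)=\sum_{i\ge1}(G\circ\psi_-)'(t-i).\tag{2}$$
Hence $\int_t^{t+1}|u'|\le\int_0^5|G'|\le1$ for small $\varepsilon$, which gives the first part of (1). It follows that $\psi_-'\le e\varepsilon$. It also follows that $\sum_{i\ge1}\psi_-'(t-i)$ converges locally uniformly, with sum at most $5e$.

We now prove by induction that
$$|\psi_-^{(j)}|\le C\varepsilon^{j-1}\psi_-'\quad(1\le j\le r),\qquad |u^{(j)}|\le C\varepsilon^j\quad(1\le j\le r-1).$$
The first bound is trivial for $j=1$. Let $j\le r-1$, and suppose that the first bound holds up to order $j$ and the second up to order $j-1$. The derivative $(G\circ\psi_-)^{(j)}$ is a sum of terms
$$G^{(q)}(\psi_-)\,\psi_-^{(j_1)}\cdots\psi_-^{(j_q)},\qquad j_1+\dots+j_q=j,$$
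each bounded by $C\varepsilon^j\psi_-'$. So (2) can be differentiated termwise $j-1$ times, and $|u^{(j)}|\le C\varepsilon^j$. Expanding $\psi_-^{(j+1)}=(e^u)^{(j)}$ gives the first bound at order $j+1$. This proves (1) for $\psi_-$. The proof for $\psi_+$ is the same, summing along forward orbits.

Translate the parameter of $\psi$ so that $\psi_-(0)=2$, and choose $k\in\mathbb Z$ with $\psi_+(k)\in[2,2+\varepsilon)$. Put
$$\gamma_-(s)=\psi_-(s/\varepsilon),\qquad\gamma_+(s)=\psi_+(k+s/\varepsilon),\qquad\gamma=(1-\chi)\gamma_-+\chi\gamma_+ .$$
By (1), these maps have $C^r$ norm at most $C$. They are monotone in the first two cases, and $g$ is a translation on $[1,4]$. So for $s\in[-\varepsilon,1]$ we have
$$|\gamma_\pm(s)-2-s|\le2\varepsilon,\qquad\gamma_\pm(s+\varepsilon)=\gamma_\pm(s)+\varepsilon,\qquad\gamma_\pm'(s)\ge e^{-1}.$$
Therefore $\gamma'\ge e^{-1}-C\varepsilon\ge1/3$ on that interval, and $\gamma:\mathbb R\to(0,5)$ is a $C^r$ diffeomorphism.

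Define $h(\psi(t))=\gamma(\varepsilon t)$. This map has the required form near both endpoints, and $hfh^{-1}(\gamma(s))=\gamma(s+\varepsilon)$. Thus $hfh^{-1}=g$ outside $\gamma([-\varepsilon,1])$. For $s\in[-\varepsilon,1]$,
$$\gamma(s+\varepsilon)-\gamma(s)=\varepsilon+\big(\chi(s+\varepsilon)-\chi(s)\big)\big(\gamma_+(s)-\gamma_-(s)\big).$$
The right side has $C^r$ norm at most $C\varepsilon$. Since $\gamma^{-1}$ has $C^r$ norm at most $C$ on $\gamma([-\varepsilon,1])$, the lemma follows. ∎

Call a point *flat* if the $r$-jet of $v=f-\mathrm{id}$ vanishes there. By Taylor's formula, a fixed point that is not flat is isolated. The following way of assembling conjugacies, using large homotheties at non-flat points, is modelled on [EM].

**Lemma 7.** Let $f$ be as in Theorem 2, with no flat point in $(0,1)$. Then $f$ can be conjugated arbitrarily $C^r$-close to the identity by diffeomorphisms that have the $r$-jet of the identity at each flat endpoint.

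*Proof.* Fix a small $\eta>0$.

*The ends.* If $0$ is not flat, put $p_0=0$. If it is flat, choose $0<s\le1/6$ such that $v$ has $C^r$ norm at most $\eta$ on $[0,s]$. Let
$$\delta=\max_{[0,s]}|v|=|v(x_0)|>0,\qquad\ell=(\delta/\eta)^{1/r}.$$
Taylor's formula at $0$ gives $\ell\le s$. The usual interpolation inequality on intervals of length $\ell$ gives
$$|v^{(j)}|\le C(\delta\ell^{-j}+\eta\ell^{r-j})\le C_1\delta\ell^{-j}\quad\text{on }[0,s],\qquad0\le j\le r.$$
Put $x_1=x_0-\ell/(2C_1)$. The case $j=1$ and $v(0)=0$ show that $x_1>0$ and that $|v|\ge\delta/2$ on $[x_1,x_0]$. Let $p_0$ be the largest fixed point below $x_1$. On $[p_0,1]$ define
$$w_0=(1-\chi_0)v+\chi_0\,v(x_0),\qquad\chi_0(x)=\chi\Big(\frac{x-x_1}{x_0-x_1}\Big).$$
This function equals $v$ near $p_0$, has no other zero, and satisfies $\|w_0\|_r\le C\delta\ell^{-r}=C\eta$.

Treat the endpoint $1$ in the same way. Between the two fixed points so obtained there are only finitely many fixed points. Indeed, fixed points can accumulate only at a flat endpoint, and in that case $v$ has no zero in $(p_0,x_0]$, or in the analogous interval on the right. List them as $p_0<\dots<p_N$, and write $w_N$ for the function constructed at $1$ if $1$ is flat.

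*The models.* Put $q_0=p_0$ and $q_N=p_N$, and choose $q_1<\dots<q_{N-1}$ in $[1/3,2/3]$. Put $A_0=\mathrm{id}$ if $0$ is flat, and $A_N=\mathrm{id}$ if $1$ is flat. For every other index put
$$A_i(x)=q_i+\Lambda(x-p_i),\qquad w_i=A_ifA_i^{-1}-\mathrm{id}=\Lambda\,v\circ A_i^{-1}.$$
Consider these $w_i$ on the one or two intervals of the subdivision $(q_j)$ adjacent to $q_i$. For large $\Lambda$ they are defined there and vanish only at $q_i$. They tend to $0$ in $C^r$ as $\Lambda\to\infty$, because $v(p_i)=v'(p_i)=0$.

On $(q_{i-1},q_i)$, both $w_{i-1}$ and $w_i$ have the sign that $v$ has on $(p_{i-1},p_i)$. Interpolate between them using $\chi$, rescaled to $[q_{i-1},q_i]$, and apply Lemma 6. We obtain $h_i:[p_{i-1},p_i]\to[q_{i-1},q_i]$ with endpoint germs $A_{i-1}$ and $A_if^{k_i}$.

The first and last target intervals have length at least $1/6$. So for large $\Lambda$ the conjugates on them satisfy $d\le C\eta$. On each of the finitely many other intervals, $d\to0$ as $\Lambda\to\infty$.

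*Gluing.* Put $h=h_if^{k_1+\dots+k_{i-1}}$ on $[p_{i-1},p_i]$, put $h=\mathrm{id}$ on $[0,p_0]$, and put $h=f^{k_1+\dots+k_N}$ on $[p_N,1]$. Near $p_i$ we have $h=A_if^{k_1+\dots+k_i}$, so $h$ is a $C^r$ diffeomorphism. Near a flat endpoint it is a power of $f$, and so it has the required jet. Finally, $d(hfh^{-1})\le C\eta$ for large $\Lambda$. ∎

*Proof of Theorem 2.* Let $Z$ be the closed set of flat points and fix $\eta>0$. The compact set $\{\max_{j\le r}|v^{(j)}|\ge\eta\}$ is covered by finitely many components of $[0,1]\setminus Z$. Apply Lemma 7 on the closures of these components, and use the identity elsewhere. The $r$-jets match at the finitely many junctions. This gives a $C^r$ conjugate of $f$ with $d\le\eta$. ∎

## 3. Spreading out a set of small measure

We now work in $\mathbb R^n$, with $r\ge1$. Cubes have sides parallel to the axes. We write $\ell(Q)$ for the side length of $Q$, $aQ$ for its concentric dilate, and $|E|$ for Lebesgue measure. A set of smooth vector fields is *bounded* if its elements have a common compact support and are uniformly bounded in each $C^k$ norm.

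We use the following result of Boutonnet, Ioana and Salehi Golsefidy. It is the corollary on continuous expanders in [BIS, §1.3.3], applied with $\Gamma=SL_{n+1}(\mathbb Q)$ and trivial subgroup $H$.

**Theorem [BIS].** Let $\nu$ be Haar measure on $G=SL_{n+1}(\mathbb R)$, and let $\Omega\subset G$ be compact with nonempty interior. There are a finite set $S\subset G$ and $\kappa>0$ such that
$$\nu(SA\cap\Omega)\ge(1+\kappa)\,\nu(A)$$
for every measurable $A\subset\Omega$ with $\nu(A)\le\nu(\Omega)/2$.

**Lemma 8.** There are a bounded set $\mathcal X$ of vector fields on $\mathbb R^n$ and $c_0>0$ with the following property. For every $m>0$ there is a finite set $\mathcal G_m$ of time-one maps of elements of $\mathcal X$ such that
$$\Big|\bigcup_{g\in\mathcal G_m}g(B)\Big|\ge c_0\quad\text{for every measurable }B\subset I_5\text{ with }|B|\ge2^{-n}m .$$

*Proof.* Let $G$ act projectively on $\mathbb RP^n\supset\mathbb R^n$. Each $Y$ in its Lie algebra defines a vector field on $\mathbb R^n$. Multiply this field by a fixed cutoff equal to $1$ on the unit ball. Let $\mathcal X$ consist of the resulting fields, for $Y$ in a ball $\mathfrak b$ about $0$. Take $\mathfrak b$ so small that their time-one maps agree with $\exp Y$ on the ball of radius $1/2$.

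Put $\pi(\gamma)=\gamma(0)$. Choose a compact neighbourhood $\Omega$ of the identity such that $\Omega\Omega^{-1}\subset\exp\mathfrak b$ and $\pi(\Omega)$ lies in the ball of radius $1/2$. Since $\pi$ is a submersion, the measure $\pi_*(\nu|_\Omega)$ has a bounded density, which is bounded below by a positive constant on some cube $I_a$. After conjugating everything by a homothety, we may assume that $a=5$.

For $B$ as in the statement, the set $A=\Omega\cap\pi^{-1}(B)$ satisfies $\nu(A)\ge m/C$. Add the identity to $S$ and iterate the expansion inequality. We obtain $k$, depending only on $m$, such that $\nu(S^kA\cap\Omega)\ge\nu(\Omega)/2$.

Only the elements of $T=S^k\cap\Omega\Omega^{-1}$ contribute to $S^kA\cap\Omega$. Hence $\pi(S^kA\cap\Omega)\subset\bigcup_{\gamma\in T}\gamma(B)$. By the upper bound on the density, this union has measure at least some $c_0>0$ independent of $m$. Let $\mathcal G_m$ consist of the cut-off versions of the elements of $T$. ∎

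The size of $\mathcal G_m$ depends on $m$. However, the derivatives of its elements and of their inverses are bounded *independently of $m$*.

Call a finite family $\mathcal Q$ of closed dyadic cubes in $I_3$ *admissible* if their interiors are disjoint and $\ell(Q')\le2\ell(Q)$ whenever $3Q\cap3Q'\ne\emptyset$. In such a family, each $3Q$ meets at most $C$ of the cubes $3Q'$.

**Lemma 9.** Let $\mathcal Q$ be admissible, with total volume at most $m\le1$. There are numbers $p_{Q,g}\ge0$, for $Q\in\mathcal Q$ and $g\in\mathcal G_m$, such that
$$\sum_gp_{Q,g}=1\ \text{ for each }Q,\qquad\sum_{Q,g}p_{Q,g}\mathbf 1_{g(3Q)}\le Cm\ \text{ everywhere}.$$

*Proof.* The last condition amounts to finitely many linear inequalities. By the minimax theorem, it suffices to show that for every finitely supported probability measure $\mu$ on $\mathbb R^n$,
$$W:=\sum_Qw_Q\le Cm,\qquad\text{where }w_Q=\min_{g\in\mathcal G_m}\mu(g(3Q)).$$
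Assume $W>0$. Put $\sigma=\sum_Qw_Q\mathbf 1_Q/|Q|$ and $\tau=W/(2m)$. Let $B$ be the union of the maximal dyadic cubes $R$ with $\int_R\sigma>\tau|R|$.

Outside $B$ we have $\sigma\le\tau$ almost everywhere. The support of $\sigma$ has measure at most $m$, so $\int_B\sigma\ge W/2$. By maximality, $\int_R\sigma\le2^n\tau|R|$ for each $R$. Hence
$$2^{-n}m\le|B|\le W/\tau=2m .$$

No $R$ is strictly contained in a cube $Q\in\mathcal Q$, because $\sigma$ would have the same average on both. So $R$ contains every $Q$ whose interior it meets, and it contains at least one. Since $\ell(R)\le2$, it follows that $B\subset I_5$. By the bounded overlap of the cubes $3Q$, every $g\in\mathcal G_m$ satisfies
$$\tau|R|<\sum_{Q\subset R}w_Q\le\sum_{Q\subset R}\mu(g(3Q))\le C\mu(g(3R)).$$

The set $g(3R)$ lies in an open cube of volume at most $C|R|$. Thus $\bigcup_gg(B)$ is covered by open cubes $R'$ with $|R'|\le C\mu(R')/\tau$. Lemma 8 and the Vitali covering lemma give
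$$c_0\le\Big|\bigcup_gg(B)\Big|\le\frac C\tau=\frac{2Cm}W .\qquad∎$$

The next lemma is a version of the classical Calderón–Zygmund decomposition for Sobolev functions. We include a proof because we need $C^r$ pieces and a finite family. Here $\nabla^rb$ denotes the collection of derivatives of order exactly $r$.

**Lemma 10.** Let $b\in C^r(\mathbb R^n,\mathbb R^n)$ be supported in $I_2$. Suppose that $\int|\nabla^rb|\le3^{-n}m\lambda$, where $0<m\le1$ and $\lambda>0$. Then
$$b=b_0+\sum_{Q\in\mathcal Q}b_Q,$$
where $\mathcal Q$ is admissible with total volume at most $m$, each $b_Q$ is supported in $2Q$, each $3Q$ lies in $I_3$, and
$$\|b_Q\|_r\le C\|b\|_r,\qquad\|b_0\|_r\le C\lambda .$$

*Proof.* Let $O$ be the union of the open cubes on which the average of $|\nabla^rb|$ exceeds $\lambda$. The maximal inequality gives $|O|\le m$. Each of these cubes therefore has side at most $1$ and meets $I_2$, so $O\subset I_3$. Outside $O$ we have $|\nabla^rb|\le\lambda$.

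The maximal closed dyadic cubes $Q$ with $9Q\subset O$ cover $O$. By maximality, $19Q\not\subset O$. This has two consequences:

* The average of $|\nabla^rb|$ on $20Q$ is at most $\lambda$.
* On $3Q$, the sup-distance to the complement of $O$ lies between $3\ell(Q)$ and $11\ell(Q)$. Hence every finite subfamily of these cubes is admissible.

Take a smooth partition of unity $(\varphi_Q)$ on $O$, with $\varphi_Q$ supported in $2Q$ and $|D^\alpha\varphi_Q|\le C\ell(Q)^{-|\alpha|}$ for $|\alpha|\le r$. Fix a smooth kernel supported in $I_1$, with integral $1$ and vanishing moments of orders $1,\dots,r$. Let $S_Q$ be convolution with this kernel at scale $\ell(Q)$. It fixes polynomials of degree at most $r$. Put $b_Q=\varphi_Q\,(b-S_Qb)$.

Let $\omega$ be the modulus of continuity of $\nabla^rb$. Taylor's formula gives
$$|D^\alpha(b-S_Qb)|\le C\ell(Q)^{r-|\alpha|}\omega(\ell(Q)),\qquad|\alpha|\le r.$$
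Hence $\|b_Q\|_r\le C\omega(\ell(Q))\le C\|b\|_r$. The overlap is bounded and only finitely many cubes exceed any given size, so $\sum b_Q$ converges in $C^r$. Let $b_0=b-\sum b_Q$. Outside $O$ we have $|\nabla^rb_0|=|\nabla^rb|\le\lambda$.

Now let $Q_0$ be one of the cubes and put $\ell=\ell(Q_0)$. The Poincaré inequality provides a polynomial $p$ of degree less than $r$ such that the average of $|b-p|$ on $20Q_0$ is at most $C\lambda\ell^r$. If $2Q$ meets $Q_0$, then $\ell/2\le\ell(Q)\le2\ell$, and so
$$|D^\alpha S_Q(b-p)|\le C\lambda\ell^{r-|\alpha|}\quad\text{on }Q_0,\qquad|\alpha|\le r.$$
On $O$ we have $b_0-p=\sum_Q\varphi_QS_Q(b-p)$. Leibniz's rule now gives $|\nabla^rb_0|\le C\lambda$ on $Q_0$.

Since $b_0$ is supported in $I_3$, it follows that $\|b_0\|_r\le C\lambda$. Finally, absorb into $b_0$ a tail of the series with norm at most $\lambda$, leaving finitely many cubes. ∎

## 4. Proof of Theorem 3

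### Elementary estimates

Write $[a,b]=aba^{-1}b^{-1}$. All diffeomorphisms in this section have compact support. There is $\varepsilon_*=\varepsilon_*(n,r)>0$ for which the following hold.

**(E1)** If $\|v\|_r\le\varepsilon_*$, then $f=\mathrm{id}+v$ is a diffeomorphism and $d(f^{-1})\le Cd(f)$. If $d(f)\le1$, then $\|w\circ f\|_r\le C\|w\|_r$.

**(E2)** If $\sum_id(f_i)\le\varepsilon_*$, then $d(f_p\cdots f_1)\le C\sum_id(f_i)$, with $C$ independent of $p$. For any maps with disjoint supports, $d(f_p\cdots f_1)=\max_id(f_i)$.

**(E3)** Let $g$ be a time-$t$ map, with $|t|\le1$, of a field in a given bounded set. If $d(f)\le\varepsilon_*$, then $d(gfg^{-1})\le C'd(f)$, where $C'$ depends only on that set and on $n,r$.

The first is standard. The second follows by induction from
$$f_p\cdots f_1-\mathrm{id}=\sum_i(f_i-\mathrm{id})\circ f_{i-1}\cdots f_1 .$$
The third follows from $g(x+v(x))-g(x)=\int_0^1Dg(x+sv(x))\,v(x)\,ds$.

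**Lemma 11.** Let $g$ be the time-one map of a field in a given bounded set, and let $d(u)\le\varepsilon$ with $\varepsilon$ small. Then $[g,u]$ is a commutator of two diffeomorphisms with $d\le C'\sqrt\varepsilon$. They are supported in any cube that contains the supports of $u$ and of the field. The constant $C'$ and the required smallness of $\varepsilon$ depend only on the bounded set and on $n,r$.

*Proof.* Let $q=\lceil\varepsilon^{-1/2}\rceil$ and let $\gamma$ be the time-$1/q$ map. Put $u_j=\gamma^ju\gamma^{-j}$ and $w=u_0u_1\cdots u_{q-1}$. Then $d(\gamma)=O(\sqrt\varepsilon)$, and $d(w)=O(\sqrt\varepsilon)$ by (E2) and (E3). From $u\gamma w\gamma^{-1}=wu_q$ we get
$$[g,u]=u_qu^{-1}=[w^{-1},u\gamma].\qquad∎$$

### Reducing the norm modulo commutators

Fix a cube $K_0$, centred at $0$, that contains $I_5$ and the supports of the fields in $\mathcal X$. Put $K=2K_0$. Fix a smooth field $\Xi$, supported in $K$, with $\Xi(x)=-x$ on $K_0$.

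**Proposition 12.** For every $\theta>0$ there are $N_\theta$ and $\varepsilon_\theta>0$ with the following property. If $f$ is supported in $I_1$ and $d(f)\le\varepsilon\le\varepsilon_\theta$, then $f=cf'$, where

* $f'$ is supported in $I_1$ and $d(f')\le\theta\varepsilon$;
* $c$ is a product of $N_\theta$ commutators of diffeomorphisms supported in $K$ with $d\le N_\theta\sqrt\varepsilon$.

*Proof.* Let $L\ge1$, to be chosen at the end. Put
$$A=L^{r-1}\varepsilon,\qquad\lambda=\varepsilon/L,\qquad m=L^{-r},\qquad\text{so that }\ mA=\lambda .$$
Constants written $C$ are independent of $L$. Constants implicit in $O(\cdot)$ may depend on $L$, but not on $f$ or $\varepsilon$. We take $\varepsilon$ small in terms of $L$.

For $u,u'$ supported in $K$ with $d=O(\varepsilon)$, write $u\sim u'$ if $u(u')^{-1}$ is a product of $O(1)$ commutators of diffeomorphisms supported in $K$ with $d=O(\sqrt\varepsilon)$. By (E1) and (E2), we may chain or multiply $O(1)$ such relations, and we may permute $O(1)$ factors in a product. By Lemma 11, we may also conjugate each factor by the time-one map of a field supported in $K$, provided the field lies in a bounded set depending only on $L$.

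*Step 1: averaging.* Conjugating by the time-$\log L$ map of $\Xi$ gives $f\sim\mathrm{id}+v$, where $v$ is supported in $I_1$, $\|v\|_0\le\lambda$ and $\|v\|_r\le A$.

Let $N$ be an integer depending only on $L$, to be chosen shortly, and put $F_j=\mathrm{id}+(j/N)v$. Then $F_jF_{j-1}^{-1}=\mathrm{id}+v_j$, where $v_j=N^{-1}v\circ F_{j-1}^{-1}$ is supported in $I_1$ and
$$\|v_j\|_0\le\lambda/N,\qquad\|v_j\|_r\le CA/N .$$

Let $t_1,\dots,t_N$ be independent random vectors with a fixed smooth density $\rho$ supported in $I_1$. Put
$$H_0=\mathrm{id},\qquad H_j=\big(\mathrm{id}+v_j(\cdot-t_j)\big)\circ H_{j-1}.$$
The $j$-th factor is the conjugate of $\mathrm{id}+v_j$ by the time-one map of the constant field $t_j$, multiplied by a fixed cutoff equal to $1$ on $I_2$ and supported in $K$. Hence $f\sim H_N$ for every outcome. Also, $d(H_j)\le CA$ by (E2).

Write $H_N=\mathrm{id}+a+b$, with
$$a=\sum_j(v_j*\rho)\circ H_{j-1},\qquad b=\sum_j\beta_j,\qquad\beta_j=\big(v_j(\cdot-t_j)-v_j*\rho\big)\circ H_{j-1}.$$
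These functions are supported in $I_2$. Since $\|v_j*\rho\|_r\le C\|v_j\|_0$, we have $\|a\|_r\le C\lambda$. Moreover $\|\beta_j\|_r\le CA/N$, and so $\|b\|_r\le CA$.

The map $H_{j-1}$ depends only on $t_1,\dots,t_{j-1}$. So for fixed $x$ and $|\alpha|\le r$, the variable $D^\alpha\beta_j(x)$ has conditional mean zero given $t_1,\dots,t_{j-1}$. These variables are therefore orthogonal, and
$$\mathbb E\,|D^\alpha b(x)|^2\le CA^2/N .$$
Hence some outcome satisfies $\int|\nabla^rb|\le CA/\sqrt N$. Fix such an outcome. Since $m\lambda=L^{-2r}A$, taking $N$ to be a large constant times $L^{4r}$ ensures that
$$\int|\nabla^rb|\le3^{-n}m\lambda .$$

*Step 2: cutting into pieces.* Apply Lemma 10 to $b$, and put $k=\mathrm{id}+\sum_Qb_Q$. By bounded overlap, $d(k)\le CA$. Then
$$H_N=h_0k,\qquad h_0=\mathrm{id}+(a+b_0)\circ k^{-1},\qquad d(h_0)\le C\lambda .$$

Partition $\mathcal Q$ into at most $C$ classes, in each of which the cubes $3Q$ are disjoint. Let $P=\lceil\#\mathcal G_m/m\rceil$, so that $P=O(1)$. Form a list $w_1,w_2,\dots$ that contains, for each class, $P$ copies of the function $P^{-1}\sum_{Q\in\text{class}}b_Q$. Put $k_s=\mathrm{id}+w_1+\dots+w_s$. Then $d(k_s)\le CA$, and the last $k_s$ is $k$.

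Since $r\ge1$ and $b_Q$ is supported in $2Q$, we have $\|b_Q\|_0\le CA\ell(Q)$. By admissibility, $|k_s-\mathrm{id}|\le CA\ell(Q)$ on $2Q$. Hence $k_s(2Q)\subset3Q$ for small $\varepsilon$.

It follows that $k_sk_{s-1}^{-1}$ is the product of the disjointly supported diffeomorphisms
$$u_{Q,s}=\mathrm{id}+P^{-1}b_Q\circ k_{s-1}^{-1},$$
where $Q$ runs over the class of $w_s$. Call these diffeomorphisms *pieces*. Each cube $Q$ has exactly $P$ pieces. They are supported in $3Q$ and satisfy $d\le CA/P$.

*Step 3: spreading the pieces.* Take the numbers $p_{Q,g}$ from Lemma 9. Assign an element of $\mathcal G_m$ to each piece, so that at most $Pp_{Q,g}+1$ pieces of $Q$ receive $g$. The *target* of such a piece is $g(3Q)$. Counting with multiplicity, each point lies in at most
$$CmP+C\,\#\mathcal G_m\le CmP\tag{3}$$
targets.

Order the pieces by decreasing $\ell(Q)$. Let $T=g(3Q)$ be a target and put $\ell=\ell(Q)$. Suppose an earlier target $g'(3Q')$ meets $T$ at a point $g'(y)$. Then $3Q'$ contains a cube of side $\ell$ that contains $y$. The image of this cube under $g'$ has volume at least $\ell^n/C$, and it lies in a ball of radius $C\ell$ that depends only on $T$. Integrating (3) over this ball shows that at most $CmP$ earlier targets meet $T$.

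Since $mP\ge1$, we can therefore colour the pieces greedily with at most $CmP$ colours, so that pieces of the same colour have disjoint targets.

Let $U_{s,g,i}$ be the product of the pieces with index $s$, assigned map $g$ and colour $i$. The number of such triples is $O(1)$, however many cubes there are. Also $d(U_{s,g,i})\le CA/P$, because the supports are disjoint. The map $k$ is the product of the $U_{s,g,i}$ in a suitable order. Consequently,
$$k\sim k':=\prod_i\Big(\prod_{s,g}g\,U_{s,g,i}\,g^{-1}\Big).$$
For a fixed colour $i$, the conjugated pieces have disjoint supports. By (E3) applied to $\mathcal X$, the inner product has $d\le CA/P$. By (E2),
$$d(k')\le C\cdot mP\cdot A/P=C\lambda .$$

*Conclusion.* We have $f\sim h_0k'$. This map is supported in $K_0$ and satisfies $d\le C\varepsilon/L$. Conjugate it by a fixed time of the flow of $\Xi$ that sends $K_0$ into $I_1$. We obtain $f'\sim f$, supported in $I_1$, with $d(f')\le C\varepsilon/L$. Since $C$ is independent of $L$, it remains to choose $L\ge C/\theta$. ∎

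### Summing the iteration

We use the classical infinite repetition trick. Given a compact set $E$, choose a point $p$ far from $E$. Choose also a time-one map $\phi$ of a compactly supported smooth field such that $\phi(x)=p+(x-p)/2$ on a ball centred at $p$ that contains $E$. If $p$ is far enough, the sets $\phi^j(E)$, $j\ge0$, are pairwise disjoint. For $u$ supported in $E$,
$$d(\phi^ju\phi^{-j})\le2^{(r-1)j}d(u).$$
Suppose the maps $u_j$ are supported in $E$ and $d(u_j)\le2^{-rj}\delta$, with $\delta\le\varepsilon_*$. Then
$$\Pi_\phi\big((u_j)_j\big)=\mathrm{id}+\sum_{j\ge0}\big(\phi^ju_j\phi^{-j}-\mathrm{id}\big)\tag{4}$$
converges in $C^r$ to a diffeomorphism with $d\le\delta$. It acts as $\phi^ju_j\phi^{-j}$ on $\phi^j(E)$ and as the identity elsewhere.

*Proof of Theorem 3.* Put $\varepsilon=d(f)$ and $\theta=4^{-r}$. Iterating Proposition 12 from $f_0=f$ gives
$$f_j=\prod_{i=1}^{N_\theta}[a_{i,j},b_{i,j}]\cdot f_{j+1},$$
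with
$$d(f_j)\le4^{-rj}\varepsilon,\qquad d(a_{i,j}),\,d(b_{i,j})\le N_\theta2^{-rj}\sqrt\varepsilon .$$
Apply (4), with $E=K$, to the sequences $(a_{i,j})_j$, $(b_{i,j})_j$, $(f_j)_j$ and $(f_{j+1})_j$. Call the results $A_i$, $B_i$, $F$ and $F'$. Comparing them on each set $\phi^j(K)$ gives
$$F=\prod_i[A_i,B_i]\cdot F',\qquad F=f\,\phi F'\phi^{-1}.$$
Therefore
$$f=\prod_i[A_i,B_i]\cdot[\phi,F']^{-1}.$$
We have $d(F')\le\varepsilon$. By Lemma 11, the last factor is a commutator of elements with $d\le C\sqrt\varepsilon$.

All the supports lie in a fixed cube. To move them into $I_2$, conjugate by a fixed smooth diffeomorphism $\mathbb R^n\to(-2,2)^n$ that is the identity on $I_1$. This leaves $f$ unchanged and, as in (E3), multiplies the bounds by a constant. ∎

*Proof of Corollary 4.* Recall the standard fragmentation lemma. Given a compact set $E\subset M$, there are finitely many smooth charts onto $\mathbb R^n$ with the following property. Every $f$ that is supported in $E$ and $C^r$-close to the identity is a product $f_1\cdots f_p$, where $f_i$ is supported in the cube $I_1$ of the $i$-th chart and $f_i\to\mathrm{id}$ as $f\to\mathrm{id}$.

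(To see this, write $f(x)=\exp_xv(x)$ and take a smooth partition of unity $(\rho_i)$ on $E$ subordinate to the cubes. Put $g_i(x)=\exp_x((\rho_1+\dots+\rho_i)(x)\,v(x))$ and $f_i=g_{i-1}^{-1}g_i$.)

By subdividing an isotopy, every element of $\mathrm{Diff}^r_c(M)_0$ is a product of arbitrarily small elements with a common compact support. So fragmentation and Theorem 3 show that the group is perfect. By Epstein's theorem [Ep], its commutator subgroup is simple when $M$ is connected. ∎

## 5. Distortion

Fix $U\subset M$ as in Theorem 5 and put $G_U=\mathrm{Diff}^r_c(U)_0$. For elements of $G_U$, let $d$ be a $C^r$ distance to the identity on $M$. The next lemma uses Avila's construction [Av].

**Lemma 13.** There are numbers $\eta_j>0$ and a constant $C_U$ with the following property. For every sequence $(g_j)_{j\ge1}$ in $G_U$ with $d(g_j)<\eta_j$, there is a finite set $S\subset\mathrm{Diff}^r_c(M)_0$ such that $g_j\in\langle S\rangle$ and $|g_j|_S\le C_Uj$ for all $j$.

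*Proof.* By fragmentation and Theorem 3, each $g_j$ is a product of a fixed number of commutators. The $i$-th commutator is supported in a chart that does not depend on $j$, and its entries are as small as we wish if $\eta_j$ is small. So it suffices to treat a single sequence $[a_j,b_j]$ in $\mathbb R^n$, where $a_j$ and $b_j$ are supported in $I_2$ and satisfy $d\le2^{-rj}\varepsilon_*$. Put $a_0=b_0=\mathrm{id}$.

Choose $\phi$ as in (4) for $E=I_2$. Let $E'$ be a ball that contains $I_2$ and the support of $\phi$, and choose $\phi_1$ as in (4) for $E'$. Put $A=\Pi_\phi((a_j)_j)$ and $B=\Pi_{\phi_1}((b_j)_j)$.

The map $A_j=\phi^{-j}A\phi^j$ is supported in $E'$ and agrees with $a_j$ on $I_2$. The map $B_j=\phi_1^{-j}B\phi_1^j$ agrees with $b_j$ on $E'$. Hence
$$[A_j,B_j]=[A_j,b_j]=[a_j,b_j].$$
This is a word of length at most $8j+4$ in $A,B,\phi,\phi_1$. All four maps belong to $\mathrm{Diff}^r_c(\mathbb R^n)_0$. ∎

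*Proof of Theorem 5.* We follow the scheme of [EM]. For each $j$, take the $j^2$-th power of a sufficiently advanced term of the given sequence. After renaming, we have
$$g_j=h_jf^{m_j}h_j^{-1},\qquad m_j\ge j^2,\qquad d(g_j)<\eta_j .$$

Consider the $C^r$-continuous one-parameter subgroups of $G_U$ that are supported in a compact subset of $U$. Their time-one maps generate a nontrivial normal subgroup, which is all of $G_U$ by Corollary 4. So there are countably many such subgroups $(\xi_i^t)_t$ whose time-one maps generate a group containing every $h_j$. Choose positive integers $N_i$ with $d(\xi_i^{1/N_i})<\eta_i$.

Apply Lemma 13 to the sequences $(g_j)$ and $(\xi_i^{1/N_i})$, and let $S$ be the union of the two finite sets. Then $\langle S\rangle$ contains every $h_j$. Add $f$ to $S$. The limit of $|f^k|_S/k$ exists by subadditivity, and for every $j$,
$$\lim_{k\to\infty}\frac{|f^k|_S}k=\lim_{p\to\infty}\frac{|h_j^{-1}g_j^ph_j|_S}{p\,m_j}\le\frac{C_Uj}{m_j}\le\frac{C_U}j .$$
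So the limit is zero. ∎

*Proof of Theorem 1.* The functions $f\mapsto\sup|\log Df|$ and, for $r\ge2$, $f\mapsto\int|D\log Df|$ are subadditive under composition. They therefore grow sublinearly along the powers of a distorted element. This proves (a)⇒(c). It also shows that a distorted circle diffeomorphism has no hyperbolic periodic point.

Assume (c). After an affine conjugation, $f$ is supported in $[0,1]$. Its restriction to $[0,1]$ is almost reducible, by Theorem 2 if $r\ge2$ and by [Na] if $r=1$. Extend the conjugators arbitrarily to elements of $\mathrm{Diff}^r_c((-1,2))$. The conjugates of $f$ are still the identity outside $[0,1]$, so (b) holds.

The implication (b)⇒(a) is Theorem 5, with $U$ a bounded interval.

On the circle, suppose that $f$ is almost reducible. Then some sequence of conjugates of $f$ converges to a rotation $R$. Some positive powers of $R$ tend to the identity, so suitable conjugates of positive powers of $f$ do too. Theorem 5, with $U=M=\mathbb S^1$, shows that $f$ is distorted. Together with [Na], this gives the classification in $\mathrm{Diff}^1_+(\mathbb S^1)$. ∎

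## References

[Av] A. Avila, *Distortion elements in $\mathrm{Diff}^\infty(\mathbb R/\mathbb Z)$*, arXiv:0808.2334.

[BIS] R. Boutonnet, A. Ioana, A. Salehi Golsefidy, *Local spectral gap in simple Lie groups and applications*, Invent. Math. 208 (2017). Section numbers refer to arXiv:1503.06473.

[BY] J. Bourgain, A. Yehudayoff, *Expansion in $SL_2(\mathbb R)$ and monotone expanders*, Geom. Funct. Anal. 23 (2013).

[EM] H. Eynard-Bontemps, E. Militon, *Almost reducibility, distortion and local perfection for diffeomorphisms of one-manifolds*, arXiv:2507.13770.

[EN1] H. Eynard-Bontemps, A. Navas, *Mather invariant, distortion, and conjugates for diffeomorphisms of the interval*, J. Funct. Anal. 281 (2021).

[EN2] H. Eynard-Bontemps, A. Navas, *How (not) to prove (un)distortion for diffeomorphisms of one-manifolds*, arXiv:2607.04001.

[Ep] D. B. A. Epstein, *The simplicity of certain groups of homeomorphisms*, Compositio Math. 22 (1970).

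[Ma] J. N. Mather, *Commutators of diffeomorphisms*, I and II, Comment. Math. Helv. 49 (1974) and 50 (1975).

[Na] A. Navas, *Sur les rapprochements par conjugaison en dimension 1 et classe $C^1$*, Compos. Math. 150 (2014).

[Se] F. Sergeraert, *Feuilletages et difféomorphismes infiniment tangents à l'identité*, Invent. Math. 39 (1977).

[Th] W. Thurston, *Foliations and groups of diffeomorphisms*, Bull. Amer. Math. Soc. 80 (1974).

[Yo] J.-C. Yoccoz, *Centralisateurs et conjugaison différentiable des difféomorphismes du cercle*, Astérisque 231 (1995).
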